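\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\FillRad}{\operatorname{FillRad}}
\newcommand{\FillVol}{\operatorname{FillVol}}
\newcommand{\UW}{\operatorname{UW}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Intrinsic Flat Collapse without Short Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a closed Riemannian manifold of small filling radius must contain a short closed geodesic. This is known for surfaces and for essential manifolds, and it is known in general if one accepts geodesic loops or geodesic nets. We prove that it fails in every dimension $n\ge 4$. We construct metrics on $\Sph^n$ in which every closed geodesic is longer than $1$, while the filling radius, the filling volume, the Urysohn $(n-1)$-width and the volumes of all unit balls tend to $0$. In particular these spheres converge to the zero space in the intrinsic flat sense.
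\end{abstract}

\maketitle

\section{Introduction}

When a closed Riemannian manifold is essential and has small volume, it contains a short noncontractible loop, and so a short closed geodesic. When the manifold is simply connected, closed geodesics still exist, but their lengths are much harder to control. Write $l(M)$ for the length of the shortest nonconstant closed geodesic in $M$. In \cite{Gromov}, Gromov asked whether every closed $n$ dimensional manifold satisfies
\begin{equation}\label{volq}
l(M)\le c(n)\vol(M)^{1/n}.
\end{equation}
Croke proved this for $\Sph^2$ \cite{Croke}. It is open for spheres of higher dimension (see for example \cite{DH}), as is the same question with the diameter on the right side.

Gromov's proof for essential manifolds passes through two filling invariants. For every closed oriented manifold,
\begin{equation}\label{chain}
\FillRad(M)\le c(n)\FillVol(M)^{1/(n+1)}\le c'(n)\vol(M)^{1/n},
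\end{equation}
and for essential ones $l(M)\le 6\FillRad(M)$. The filling radius is also at most a third of the diameter \cite{Katz}. So both open questions would follow from their filling radius form:
\begin{equation}\label{fillq}
l(M)\le c(n)\FillRad(M).
\end{equation}
There is considerable evidence for (\ref{fillq}). Sabourau proved it for $\Sph^2$ \cite{Sab1}, so it holds for all closed surfaces. He also proved it in all dimensions with geodesic loops in place of closed geodesics \cite{Sab2}. Nabutovsky and Rotman proved it in all dimensions for stationary $1$-cycles, which are geodesic nets \cite{NR}. To our knowledge, (\ref{fillq}) itself has remained undecided in every dimension $n\ge3$.

Here we show that it is false when $n\ge 4$. Below, $\UW_{n-1}$ is the Urysohn width, and $\mathbf{0}$ is the zero integral current space of Sormani and Wenger \cite{SW}.

\begin{thm}\label{main}
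Let $n\ge4$ and let $M=\Sph^n$. More generally, let $M=\partial(W\times D^5)$, where $W$ is a compact connected oriented manifold of dimension $n-4$, with or without boundary. There is a constant $C$ such that for all sufficiently large $\lambda$ there is a smooth Riemannian metric $g_\lambda$ on $M$ with the following properties.
\begin{enumerate}
\item Every nonconstant closed geodesic has length greater than $1$.
\item Every ball of radius $\rho\ge1$ has volume at most $C\lambda^{-4}\rho^n$.
\item $\FillVol(M,g_\lambda)\le C\lambda^{6}e^{-\lambda/n}$.
\end{enumerate}
In particular, $\FillRad(M,g_\lambda)\to0$ and $\UW_{n-1}(M,g_\lambda)\to 0$ as $\lambda\to\infty$, and $(M,g_\lambda)$ converges to $\mathbf{0}$ in the intrinsic flat sense.
\end{thm}

Rescaling, we obtain the following.

\begin{cor}
For $n\ge4$, the length of the shortest closed geodesic on a Riemannian $\Sph^n$ is not bounded above by any function of the filling radius, by any function of the filling volume, or by any function of the Urysohn $(n-1)$-width.
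\end{cor}

Guth proved that a manifold whose unit balls all have small volume has small width \cite{Guth}. So the version of (\ref{volq}) which assumes only that unit balls are small holds in all the cases listed above. Theorem~\ref{main} shows that this local version also fails for closed geodesics. Smallness of balls is the macroscopic analogue of positive scalar curvature, a condition under which Liokumovich, Maximo and Rotman have bounded $l(M)$ in dimension three \cite{LMR}.

The total volumes of our metrics tend to infinity, so we do not decide (\ref{volq}). What we show is that neither of the intermediate invariants in (\ref{chain}) controls $l(M)$.

The construction resembles an example of Sinaei and Sormani \cite[Section 4.3]{SS}. They give warped metrics on $\Sph^4$ in which a region with infinite fundamental group is closed up by a piece that collapses along its fibers and disappears in the intrinsic flat limit. Thus a simply connected manifold can carry covering data on a large region. We build $\Sph^4$ around a region $\Tor^2\times(\text{rectangle})$, and we collapse the fibers everywhere. A short closed geodesic cannot reach across the pieces which kill the fundamental group of this region. It therefore has a class $v=(v_1,v_2)\in\Z^2$, and it must lie over a critical point of the length of $v$.

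The new ingredient is a shear of the tori, which have area $e^{-\lambda}$. It makes short loops with $v_1v_2>0$ slide toward one pole and short loops with $v_1v_2<0$ slide toward the other. Each family has critical points, but only in a place where that family is long. The other family is very short there, and this keeps the area of the torus small. Our level sets carry Sol metrics, which were used by Pittet to produce systolic freedom \cite{Pittet}. For general Reeb flows the analogue of (\ref{volq}) is known to fail \cite{ABHS}, but those flows are not geodesic flows.

Section 2 reviews the filling invariants and prepares some elementary tools. In Section 3 we prove Theorem~\ref{main}. Section 4 contains further examples, and Section 5 lists open questions.

\section{Background}

In Subsection~\ref{s-fill} we recall the filling invariants and state the published theorems that we apply. Subsection~\ref{s-ode} has two standard ways of excluding closed geodesics. In Subsection~\ref{s-close} we describe how to close up a family of spheres. All closed geodesics are nonconstant and parametrized by arclength. They need not be simple.

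\subsection{Filling Invariants and Intrinsic Flat Convergence}\label{s-fill}

Let $M$ be a closed oriented Riemannian $n$-manifold. The map $x\mapsto d(x,\cdot)$ is a distance preserving embedding of $M$ into the Banach space $\ell^\infty(M)$. We use the integral currents of Ambrosio and Kirchheim \cite{AK}, and write $\mass$ for their mass.

\begin{defn}\cite{Gromov}
The filling radius of $M$ is the infimum of those $\rho$ for which $[M]$ is null homologous in the $\rho$-neighborhood of $M$ in $\ell^\infty(M)$. The filling volume is the infimum of the masses of integral currents in $\ell^\infty(M)$ with boundary $[M]$. The Urysohn width $\UW_k(M)$ is the infimum of those $\rho$ for which there is a continuous map from $M$ to a $k$ dimensional complex whose fibers have diameter at most $\rho$.
\end{defn}

By the definition of the intrinsic flat distance in \cite{SW},
\begin{equation}\label{IF}
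d_{\mathcal F}(M,\mathbf{0})\le\FillVol(M).
\end{equation}
Gromov proved in \cite[Appendix 1]{Gromov} that
\begin{equation}\label{FRUW}
\FillRad(M)\le\tfrac12\UW_{n-1}(M).
\end{equation}

\begin{thm}\cite{Guth}\label{Guth}
There is $\epsilon_n>0$ with the following property. If for some $\rho>0$ every ball of radius $\rho$ in a closed Riemannian $n$-manifold $M$ has volume less than $\epsilon_n\rho^n$, then $\UW_{n-1}(M)\le\rho$.
\end{thm}

The next theorem is Gromov's isoperimetric inequality, in the form proven by Wenger.

\begin{thm}\cite{Gromov,Wenger}\label{isop}
For each $k\ge1$ there is $C_k$ such that every integral $k$-cycle $Z$ in a Banach space is the boundary of an integral current of mass at most $C_k\mass(Z)^{1+1/k}$.
\end{thm}

\subsection{Excluding Closed Geodesics}\label{s-ode}

If $c$ is a geodesic and $Z$ is a vector field, then the derivative of $g(Z,\dot c)$ is $\frac12(\mathcal L_Zg)(\dot c,\dot c)$. Thus every closed geodesic satisfies
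\begin{equation}\label{virial}
\oint(\mathcal L_Zg)(\dot c,\dot c)=0.
\end{equation}

We also need a variant of Yorke's observation that a slowly varying force has no short periodic orbits \cite{Yorke}.

\begin{lem}\label{Yorke}
Let $b:\R/\ell\Z\to\R^2$ be a $C^2$ curve with $\ell\le1$ and $|\dot b|\le2$. Suppose that $\ddot b=F(b)+E$, where $|DF|\le\kappa$ at the points of the curve and $|E|\le\kappa|\dot b|^2$. If $\kappa<1/5$, then $b$ is constant.
\end{lem}

\begin{proof}
Let $m=\max|\dot b|$. Any two values of $\ddot b$ differ by at most $\kappa m+2\kappa m^2\le5\kappa m$. Since $\ddot b$ has mean zero, $|\ddot b|\le5\kappa m$. Since $\dot b$ also has mean zero, $m\le5\kappa m$. So $m=0$.
\end{proof}

\subsection{Closing a Family of Spheres}\label{s-close}

We first smooth the tip of a cone.

\begin{lem}\label{cap}
Let $k$ be a metric on $\Sph^m$ and let $a>0$. There is a smooth metric on $\R^{m+1}$, given in polar coordinates by $du^2+k_u$, such that $\partial_uk_u$ is positive definite for $u>0$ and $k_u=a^2u^2k$ for $u\ge1$. This metric has no closed geodesics.
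\end{lem}

\begin{proof}
Let $k_0$ be the round metric. Choose a smooth function $\alpha$ with $\alpha'>0$ on $(0,\infty)$, such that $\alpha(u)=u^2$ near $0$ and $\alpha(u)k_0<a^2u^2k$ for $u\in[\frac12,1]$. Let $\beta$ be smooth and nondecreasing, with $\beta=0$ for $u\le\frac12$ and $\beta=1$ for $u\ge1$. Set
\[
k_u=(1-\beta)\,\alpha\, k_0+\beta\, a^2u^2k .
\]
Then $\partial_uk_u>0$. The field $Z=u\partial_u$ is smooth, and $\mathcal L_Zg=2du^2+u\,\partial_uk_u$ is positive definite, also at the origin. Now apply (\ref{virial}).
\end{proof}

Fix a smooth function $\varphi$ such that $\varphi=0$ on $(-\infty,-1]$, $0<\varphi'\le1$ on $(-1,\infty)$, and $\varphi(s)=s+\frac12$ for $s\ge0$.

Let $W$ be a compact Riemannian manifold whose boundary, if it is not empty, has a product collar $\partial W\times[-2,0]$ with coordinate $s$. Let $\hat W$ be obtained by attaching the cylinder $\partial W\times[0,\lambda^2-\frac12]$. On $\hat W$ define
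\begin{equation}\label{psi}
\psi=1-\lambda^{-2}\varphi(s),
\end{equation}
with $\psi=1$ away from the collar and the cylinder. This function is $\lambda^{-2}$-Lipschitz. On the cylinder it equals $\lambda^{-2}u$, where $u=\lambda^2-\frac12-s$ is the distance to $\partial\hat W$.

\begin{defn}\label{closing}
Let $k_w$, $w\in\hat W$, be a smooth family of metrics on $\Sph^m$ which is constant on each component of the cylinder. Give $\hat W\times\Sph^m$ the metric $g_{\hat W}+\psi^2k_w$. Over the cylinder this is the product of $\partial W$ with a cone. Replace that cone by the smooth metric of Lemma~\ref{cap}, with $a=\lambda^{-2}$. We call the resulting smooth metric on $\partial(W\times D^{m+1})$ the closing of the family $k_w$.
\end{defn}

The closing has the form $g_{\hat W}+\hat k_w$. We have $\hat k_w=\psi^2k_w$ wherever $\psi\ge\lambda^{-2}$, and everywhere
\begin{equation}\label{khat}
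\hat k_w\le\max\{\psi,\lambda^{-2}\}^2\,k_w\le k_w.
\end{equation}

\begin{lem}\label{balls}
Let $d=\dim W$, and suppose that the following hold for all $w\in \hat W$ and all $\rho\ge1$.
\begin{enumerate}
\item[(a)] Balls of radius $\rho$ in $\hat W$ have volume at most $C_0\rho^d$.
\item[(b)] $\vol(\Sph^m,k_w)\le C_0\lambda^{2m-4}$.
\item[(c)] There is a map $\pi$ from $\Sph^m$ to a metric space, independent of $w$ and $1$-Lipschitz for $k_w$, such that the preimage of any ball of radius $\rho$ has $k_w$-volume at most $C_0\lambda^{-4}\rho^m$.
\end{enumerate}
Then in the closing every ball of radius $\rho\ge1$ has volume at most $C\lambda^{-4}\rho^{m+d}$, where $C$ depends only on $C_0$ and $m$.
\end{lem}

\begin{proof}
Such a ball projects into a ball $B$ of radius $\rho$ in $\hat W$. Let $\psi_0$ be the value of $\psi$ at the center of $B$. By (a), it suffices to bound by $C\lambda^{-4}\rho^m$ the volume of the part of the ball in each fiber.

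If $\psi_0\le3\rho\lambda^{-2}$, then $\hat k_w\le(4\rho\lambda^{-2})^2k_w$ on $B$. By (b), the whole fiber has volume at most $4^mC_0\lambda^{-4}\rho^m$.

Otherwise $\frac23\psi_0\le\psi\le\frac43\psi_0$ on $B$, and $\hat k_w=\psi^2k_w$ there. So $\pi$ maps our ball into a ball of radius $3\rho/(2\psi_0)\ge1$. By (c), the part in each fiber has volume at most
\[
\Big(\frac{4\psi_0}{3}\Big)^mC_0\lambda^{-4}\Big(\frac{3\rho}{2\psi_0}\Big)^m=2^mC_0\lambda^{-4}\rho^m. \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}}

Throughout this section $\lambda$ is large, $C$ denotes constants independent of $\lambda$, and
\[
\epsilon=e^{-\lambda},\qquad A=\lambda e^{\lambda},\qquad T=2\lambda.
\]

\begin{proof}
We first build a metric on $\Sph^4$, and then establish the theorem through six claims.

\smallskip
\noindent{\bf The level sets.}
Let $(x,y)$ be coordinates on $\Tor^2=\R^2/\Z^2$. We view $\Sph^3$ as $\Tor^2\times[-T-4,T+4]$, with the $y$-circles collapsed at $t=T+4$ and the $x$-circles collapsed at $t=-T-4$. For $\theta\in[-\lambda,\lambda]$ we define a metric
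\[
k_\theta=A^2dt^2+G_{\theta,t}
\]
on $\Sph^3$, where $G_{\theta,t}$ is a flat metric on $\Tor^2$. For $t\ge0$ we take
\begin{equation}\label{tri}
G_{\theta,t}=f^2(dy+\omega\,dx)^2+h^2dx^2 .
\end{equation}
On $0\le t\le T+3$ the three functions are
\begin{equation}\label{fhw}
f^2=\epsilon e^{-t}\cosh\theta,\qquad
h^2=\frac{\epsilon e^{t}}{\cosh\theta},\qquad
\omega=\chi(t)\,e^t\tanh\theta .
\end{equation}
Here $\chi$ is the translate by $T$ of a fixed cutoff function, with $\chi=1$ for $t\le T+1$ and $\chi=0$ for $t\ge T+2$.

On $T+3\le t\le T+4$ we keep $\omega=0$ and modify the functions $f_0,h_0$ given by (\ref{fhw}). Let $L(t)=2\pi A(T+4-t)$. Let $\beta(t)$ be a nondecreasing cutoff function which equals $1$ near $T+4$, and which is supported so close to $T+4$ that $L<f_0$ on its support for every $\theta$. Set $f=(1-\beta)f_0+\beta L$. Set $h=h_0(\theta,\tilde t(t))$, where $\tilde t\le t$ is smooth and nondecreasing, equals $t$ for $t\le T+3$, and is constant near $T+4$. Near $t=T+4$ the metric $k_\theta$ is then the product of a flat disk and a circle, so it is smooth. For all $t\ge0$ we have $\partial_tf<0$ and $fh\le\epsilon$.

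Expanding (\ref{tri}) where $\chi=1$ gives
\begin{equation}\label{sol}
G_{\theta,t}=\epsilon\big[\cosh\theta\,(e^tdx^2+e^{-t}dy^2)+2\sinh\theta\,dx\,dy\big].
\end{equation}
This is invariant under $(t,x,y)\mapsto(-t,y,x)$. We use this symmetry to define $G_{\theta,t}$ for $t\le0$. So (\ref{sol}) holds for $|t|\le T+1$, and every torus satisfies
\begin{equation}\label{area}
\operatorname{Area}(\Tor^2,G_{\theta,t})\le\epsilon.
\end{equation}

\smallskip
\noindent{\bf The four-sphere.}
Fix a smooth odd function $\zeta$ with $\zeta'>0$ on $(-1,1)$ and $\zeta=1$ on $[1,\infty)$. Let
\[
\theta(r)=\lambda\,\zeta(r/\lambda^2),\qquad\text{so that}\qquad |\theta'|+|\theta''|\le C/\lambda .
\]
Let $N=(\Sph^4,g_N)$ be the closing of the family $k_{\theta(r)}$ over the interval $[-\lambda^2,\lambda^2]$. In Definition~\ref{closing} we now have $s=|r|-\lambda^2$. On the region $|r|\le\lambda^2+1$,
\begin{equation}\label{gN}
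g_N=dr^2+\psi(r)^2\big(A^2dt^2+G_{\theta(r),t}\big),\qquad \psi\ge1-2\lambda^{-2}.
\end{equation}
For $t\ge T$ we have $h^2\ge e^{\lambda}/\cosh\lambda>3/2$. Therefore
\begin{equation}\label{long}
\psi h>1\qquad\text{for } |r|\le\lambda^2+1 \text{ and } t\ge T .
\end{equation}

In the first three claims, $c$ is a closed geodesic in $N$ of length $\ell\le1$. We will reach a contradiction.

\smallskip
Our first claim: {\em The geodesic $c$ lies in the region
\[
U=\{|r|\le\lambda^2+1,\ |t|\le T+3\},
\]
which is the product of $\Tor^2$ with a rectangle.}

\smallskip
By Lemma~\ref{cap}, $c$ is not contained in $\{|r|>\lambda^2\}$. Since $r$ varies by at most $\frac12$ along $c$, the geodesic lies in $\{|r|<\lambda^2+1\}$. By (\ref{gN}), $t$ varies by less than $1$ along $c$. So if the claim fails, we may assume by symmetry that $c$ lies in $\{t>T+2\}$. There $\omega=0$ and
\[
g_N=dr^2+\psi^2\big(d\varrho^2+f^2dy^2+h^2dx^2\big),\qquad \varrho=A(T+4-t),
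\]
where $(\varrho,y)$ are polar coordinates on a disk.

The momentum $\psi^2h^2\dot x$ is constant along $c$. If it were nonzero, then $c$ would wind at least once around the $x$-circle, and (\ref{long}) would give $\ell>1$. So $\dot x=0$.

Consider the smooth vector field $Z=\varrho\,\partial_\varrho$. On vectors with $dx=0$ we have
\[
\mathcal L_Zg_N=2\psi^2\big(d\varrho^2+\varrho f\,\partial_\varrho f\,dy^2\big).
\]
Since $\partial_\varrho f>0$, this form is nonnegative and vanishes only on multiples of $\partial_r$. This is also true on the axis, near which $f=2\pi\varrho$. By (\ref{virial}), $\dot c$ is everywhere a multiple of $\partial_r$. So $r$ is strictly monotone along a closed curve, which is impossible. This proves the first claim.

\smallskip
For $v\in\Z^2$ define a function on the rectangle by
\[
E_v(r,t)=\psi(r)^2\,G_{\theta(r),t}(v,v).
\]
It is the squared length of the straight loop of class $v$ in the torus over $(r,t)$.

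\smallskip
Our second claim: {\em The geodesic $c$ is a straight loop of some class $v\ne0$ in a single torus. This torus lies over a critical point of $E_v$ at which $E_v\le1$.}

\smallskip
Put $\tau=At$. Write $c=(b,z)$, with $b=(r,\tau)$ in the rectangle and $z\in\Tor^2$. The metric is invariant under translations of the torus, so the covector $p=\psi^2G(\dot z,\cdot)=p_1dx+p_2dy$ is constant along $c$. With this $p$ fixed, define on the rectangle
\[
V=\psi^{-2}\,G^{-1}(p,p).
\]
Along $c$ we have $V=\psi^2G(\dot z,\dot z)\le1$. The remaining geodesic equations are
\begin{equation}\label{eom}
\ddot r=\psi\psi'\dot\tau^2-\tfrac12\partial_rV,\qquad
\ddot\tau=-2\frac{\psi'}{\psi}\,\dot r\dot\tau-\frac1{2\psi^2}\,\partial_\tau V .
\end{equation}

We check that $V$ varies slowly. By symmetry we may work where $t\ge0$. By (\ref{tri}),
\[
G^{-1}(p,p)=P^2+Q^2,\qquad P=\frac{p_2}{f},\qquad Q=\frac{p_1-\omega p_2}{h}.
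\]
From (\ref{fhw}) we have $f/h=e^{-t}\cosh\theta$, and therefore
\begin{align*}
\partial_tP&=\tfrac12P, & \partial_tQ&=-\tfrac12Q-(\chi+\chi')\sinh\theta\;P,\\
\partial_\theta P&=-\tfrac12\tanh\theta\;P, & \partial_\theta Q&=\tfrac12\tanh\theta\;Q-\frac{\chi}{\cosh\theta}\,P .
\end{align*}
The coefficients in the first line, and their first derivatives in $(t,\theta)$, are bounded by $Ce^\lambda$. Those in the second line, and their first derivatives, are bounded by $C$. Now $\partial_\tau=\lambda^{-1}e^{-\lambda}\partial_t$, and differentiating in $r$ amounts to applying $\theta'\partial_\theta$. So the first and second derivatives of $(P,Q)$ in the coordinates $(r,\tau)$ are bounded by $C\lambda^{-1}|(P,Q)|$. Also $|\psi'|+|\psi''|\le C\lambda^{-2}$. Thus, in these coordinates,
\begin{equation}\label{slow}
|DV|+|D^2V|\le C\lambda^{-1}V .
\end{equation}

By (\ref{slow}) and the bound $V\le1$ along $c$, the system (\ref{eom}) satisfies the hypotheses of Lemma~\ref{Yorke} with $\kappa=C/\lambda$. So $b$ is constant once $\lambda$ is large. Then $\dot z$ is constant, and since $c$ is closed, $\dot z=v/\ell$ for some $v\in\Z^2\setminus\{0\}$. Hence $E_v(b)=\ell^2\le1$. By (\ref{eom}) we have $DV(b)=0$. Differentiating the inverse of the matrix $\psi^2G$ gives $DV(b)=-\ell^{-2}DE_v(b)$. This proves the second claim.

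\smallskip
Our third claim: {\em If $v\in\Z^2\setminus\{0\}$, then $E_v>1$ at every critical point of $E_v$ in the rectangle. Consequently $l(N)>1$.}

\smallskip
Suppose that $(r,t)$ is a critical point with $E_v(r,t)\le1$.

First let $t\ge T$. By (\ref{tri}) we have $E_v\ge\psi^2h^2v_1^2$, so (\ref{long}) forces $v_1=0$. Then $E_v=\psi^2f^2v_2^2$, whose $t$-derivative is negative. This is a contradiction, and the case $t\le-T$ is symmetric.

So $|t|<T$, and by (\ref{sol}),
\[
E_v=\epsilon\psi^2\big[\cosh\theta\,(v_1^2e^t+v_2^2e^{-t})+2v_1v_2\sinh\theta\big].
\]
The equation $\partial_tE_v=0$ says that $v_1^2e^t=v_2^2e^{-t}$. So $v_1v_2\ne0$, and both sides equal $|v_1v_2|$. For this value of $t$, and for all $r$,
\begin{equation}\label{key}
E_v=2\epsilon\,|v_1v_2|\,\psi(r)^2e^{\pm\theta(r)},
\end{equation}
where the sign is that of $v_1v_2$. Since $\psi$ is even and $\theta$ is odd, it suffices to treat the plus sign.

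For $r\le\lambda^2-1$ we have $\psi'\ge0$ and $\theta'\ge0$. They do not vanish together, because $\theta'>0$ for $|r|<\lambda^2$ and $\psi'>0$ for $r<1-\lambda^2$. So (\ref{key}) has positive derivative there. Our critical point must therefore have $r>\lambda^2-1$. Then $\theta(r)\ge\lambda-C/\lambda$, and
\[
E_v\ge2(1-2\lambda^{-2})^2e^{-C/\lambda}>1 .
\]
This contradiction proves the third claim.

\smallskip
\noindent{\bf The manifold $M$.}
Fix a metric on $W$, independent of $\lambda$, with a product collar of length at least $2$. Scale it so that neither $W$ nor $\partial W$ has a closed geodesic of length at most $1$. Let $g_\lambda$ be the closing of the constant family $g_N$ over $W$. It is a metric on $M=\partial(W\times D^5)$. When $W$ is a point we recover $N$, and when $W$ is a disk we obtain $\Sph^n$.

\smallskip
Our fourth claim: {\em Property (1) holds.}

\smallskip
Let $c$ be a closed geodesic in $M$ of length at most $1$. In a Riemannian product, the projections of $c$ are closed geodesics or points, they are no longer than $c$, and at least one of them is not a point.

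The region $\{s>0\}$ is the product of $\partial W$ with a ball as in Lemma~\ref{cap}. So $c$ is not contained in it. The region where $\psi=1$ lies in the product $W\times N$. So, by the third claim, $c$ is not contained there either.

Hence $c$ meets $\{s>-1\}$ and lies in $\{-\frac32\le s\le\frac12\}$, where the metric is $g_{\partial W}+ds^2+\psi(s)^2g_N$. If $z$ is the projection of $c$ to $N$, then
\[
\ddot s=\psi\,\psi'(s)\,|\dot z|_{g_N}^2\le0 .
\]
So $s$ is constant. This constant is greater than $-1$, so $\psi'(s)<0$ and $\dot z=0$. Then $c$ is a closed geodesic of $\partial W$, contrary to the choice of the metric. This proves the fourth claim.

\smallskip
Our fifth claim: {\em Property (2) holds.}

\smallskip
We apply Lemma~\ref{balls} twice. First take $m=3$, the family $k_{\theta(r)}$, and $\pi=At$. The base is an interval, so (a) holds. By (\ref{area}),
\[
\vol(\Sph^3,k_\theta)\le\epsilon A(2T+8)\le C\lambda^2,
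\]
and the preimage under $\pi$ of an interval of radius $\rho$ has volume at most $2\epsilon\rho$. So (b) and (c) hold, and balls of radius $\rho\ge1$ in $N$ have volume at most $C\lambda^{-4}\rho^4$. Integrating over $r$ also gives $\vol(N)\le C\lambda^4$.

These two estimates are (c) and (b) for $m=4$, the constant family $g_N$, and $\pi$ the identity. Hypothesis (a) holds because $\hat W$ is a fixed manifold with a cylinder attached. This proves the fifth claim.

\smallskip
Our sixth claim: {\em Property (3) holds.}

\smallskip
We fill $M$ one cell at a time, by the usual induction over skeleta. Let $R$ be the full rectangle of coordinates $(r,\tau)$ on $N$, with its Euclidean metric. Its sides have lengths at most $4\lambda^2$ and $CA\lambda$. Let $B=R\times\hat W$. Our coordinates define a Lipschitz map
\[
\Phi:\Tor^2\times B\to M\subset\ell^\infty(M),\qquad \Phi_\#[\Tor^2\times B]=[M].
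\]
By (\ref{khat}), applied to both closings,
\begin{equation}\label{dom}
\Phi^*g_\lambda\le g_B+G_{\theta(r),t}.
\end{equation}
Over every point of $\partial B$, the map $\Phi$ collapses at least one of the two circle factors of $\Tor^2$.

Divide $R$ into rectangles with sides between $\frac12$ and $1$. Divide $\hat W$ using a fixed smooth triangulation of $W$, together with products of boundary simplices and intervals of length between $\frac12$ and $1$. The product cell structure on $B$ has at most $C\lambda^6e^\lambda$ cells. Each cell has volume at most $C$ in its own dimension, and at most $C$ faces.

For an oriented $j$-cell $\sigma$ let $J(\sigma)=\Phi_\#[\Tor^2\times\sigma]$. This is an integral $(j+2)$-current, and $\partial J(\sigma)=J(\partial\sigma)$. By (\ref{area}) and (\ref{dom}) we have $\mass(J(\sigma))\le C\epsilon$. If $\sigma\subset\partial B$, then $J(\sigma)=0$, since the Jacobian of $\Phi$ vanishes on $\Tor^2\times\sigma$.

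By induction on $j$ we define integral currents $H(\sigma)$ in $\ell^\infty(M)$, extended linearly to cellular chains, such that
\begin{equation}\label{homotopy}
\partial H(\sigma)=J(\sigma)-H(\partial\sigma),\qquad
\mass(H(\sigma))\le C\epsilon^{1+\frac1{j+2}} .
\end{equation}
For $\sigma\subset\partial B$ take $H(\sigma)=0$. For any other cell, the inductive hypothesis shows that $J(\sigma)-H(\partial\sigma)$ is a $(j+2)$-cycle of mass at most $C\epsilon$. Theorem~\ref{isop} then provides $H(\sigma)$.

Now sum (\ref{homotopy}) over the cells of top dimension $j=n-2$. The interior faces cancel, and $H$ vanishes on the boundary faces. So $\partial H(B)=[M]$, and
\[
\FillVol(M,g_\lambda)\le\mass(H(B))\le C\lambda^6e^{\lambda}\epsilon^{1+1/n}=C\lambda^6e^{-\lambda/n}.
\]
This proves the sixth claim.

\smallskip
It remains to deduce the last sentence of the theorem. By (2), every ball of radius at most $1$ has volume at most $C\lambda^{-4}$. Theorem~\ref{Guth}, with $\rho$ a large constant multiple of $\lambda^{-4/n}$, gives $\UW_{n-1}(M,g_\lambda)\le C\lambda^{-4/n}$. By (\ref{FRUW}) the filling radius also tends to $0$. Finally, (3) and (\ref{IF}) give the intrinsic flat convergence to $\mathbf{0}$.
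\end{proof}

\section{Examples}

In this section we locate a closed geodesic of nearly minimal length in our spheres, and record two consequences of Theorem~\ref{main}.

\subsection{The Role of the Shear}

\begin{example}
The sphere $N$ of Section 3 satisfies $1<l(N)\le\sqrt2$. If the shear is removed by taking $\theta\equiv0$, then the resulting sphere has a closed geodesic of length $\sqrt{2}\,e^{-\lambda/2}$.
\end{example}

\begin{proof}
By (\ref{eom}), the straight loop of class $v$ over a critical point of $E_v$ is a closed geodesic. Take $v=(1,1)$ and $t=0$. Then $\partial_tE_v=0$ and $E_v=2\epsilon\psi^2e^\theta\le2$. As a function of $r$, this increases for $r\le\lambda^2-1$ and decreases for $r\ge\lambda^2$. So it has a critical point in between. When $\theta\equiv0$, the point $r=t=0$ is already critical, and $E_v=2\epsilon$ there.
\end{proof}

\subsection{Short Nets without Short Closed Geodesics}

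\begin{example}
For each $n\ge4$ there are metrics on $\Sph^n$ with $l>1$ which contain nontrivial stationary $1$-cycles of arbitrarily small mass. So, in a fixed dimension, $l$ is not bounded by a multiple of the least mass of such a cycle.
\end{example}

\begin{proof}
By \cite{NR}, every closed oriented $n$-manifold contains a nontrivial stationary $1$-cycle of mass at most $c(n)\FillRad(M)$. Apply this to the metrics $g_\lambda$.
\end{proof}

\subsection{Widths of Higher Codimension}

\begin{example}
For each $m\ge1$ there are metrics on the $4m$ dimensional manifold $(\Sph^4)^m$ with $l>1$ and with $\UW_{3m}$ arbitrarily small.
\end{example}

\begin{proof}
Take the product of $m$ copies of $N$. A closed geodesic projects to a closed geodesic, of no greater length, in at least one factor. So $l>1$. By Theorem~\ref{main}, $N$ maps to a $3$ dimensional complex with fibers of diameter at most $C/\lambda$. The product of these maps has a $3m$ dimensional target and fibers of diameter at most $C\sqrt m/\lambda$.
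\end{proof}

\section{Open Questions}

\begin{quest}
Does (\ref{fillq}) hold on $\Sph^3$? This is the only dimension left. Our construction uses two directions for the torus and two for its base, so it does not apply there.
\end{quest}

\begin{quest}
Does every simply connected closed manifold of dimension at least $4$ carry metrics with $l>1$ and arbitrarily small filling radius? By Gromov's theorem, no essential manifold does.
\end{quest}

\begin{quest}
Does (\ref{volq}) hold for all metrics on $\Sph^4$ which are invariant under the standard action of $\Tor^2$? In our examples the factor $A$, which is needed for (\ref{slow}), uses up the volume saved by collapsing the tori. We do not know whether some other choice of tori avoids this.
\end{quest}

\end{document}
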